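\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fct}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\newtheorem{qst}[thm]{Question}

\newcommand{\bN}{\mathbf N}
\newcommand{\bR}{\mathbf R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\cconv}{\overline{conv}}
\renewcommand{\labelenumi}{\textnormal{(\roman{enumi})}}

\begin{document}

\title[Coarse embeddings and canonical bases]{Coarse embeddings into superstable spaces and continuity of canonical bases}
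\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We answer a question of Kalton: an infinite-dimensional Banach space which embeds coarsely into a superstable Banach space contains an isomorphic copy of $\ell_p$ for some $1 \leq p < \infty$.
  Braga \& Swift had obtained an $\ell_p$ spreading model.
  The proof has three parts.
  \begin{itemize}
  \item We compare logic convergence with convergence of canonical bases along orbits of translations, and so replace an arbitrary stable function on a Banach space with a uniformly continuous one.
  \item We deduce that a Banach space embeds coarsely into a superstable metric space if and only if it embeds uniformly into one, if and only if it admits an equivalent superstable quasi-norm.
  \item We find almost isometric copies of $\ell_p$ for such a quasi-norm.
    As a result, any map into a superstable space which separates distances at most $r$ from distances at least $R$ yields copies of $\ell_p$ with constant arbitrarily close to $R/r$.
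  \end{itemize}
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

This paper settles a problem of Kalton on the large scale geometry of Banach spaces.
Krivine \& Maurey \cite{KM}, extending a theorem of Aldous \cite{Aldous} on subspaces of $L_1$, proved that every infinite-dimensional stable Banach space contains some $\ell_p$.
Raynaud \cite{Raynaud} called a Banach space \emph{superstable} when all its ultrapowers are stable, and proved that $\ell_p$ is also contained, for some $p$, in every infinite-dimensional Banach space which embeds \emph{uniformly} into a superstable one.
Kalton \cite[Problem~6.6]{Kalton} asked whether the same holds for \emph{coarse} embeddings.
The best answer so far is that of Braga \& Swift \cite{BS}, who obtained a spreading model isomorphic to $\ell_p$.
In model-theoretic terms, they found an indiscernible $\ell_p$-sequence in an elementary extension, whereas the problem asks for an $\ell_p$-sequence in the space itself.
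The difference is a real one: every infinite-dimensional subspace of Tsirelson's space has an $\ell_1$ spreading model, and none is isomorphic to any $\ell_p$.
We show that the answer to Kalton's question is positive.

The difficulty is that a coarse embedding carries no information at small distances.
If it happens to be uniformly continuous, a result of Rosendal \cite{Rosendal} reduces the problem to Raynaud's theorem.
If the target is a Hilbert space, uniform continuity can be restored by extending the map from a net, as in Johnson \& Randrianarivony \cite{JR} and Randrianarivony \cite{Ran}.
For general targets, Naor \cite{Naor} showed that such extensions need not exist.
We therefore leave the map alone and work with the types which it defines.
There is a parallel with Ben Yaacov, Berenstein \& Henson \cite{BBH}, who single out \emph{convergence of canonical bases} as a mode of convergence of types, lying between logic convergence and metric convergence, and study when a weaker mode can be promoted to a stronger one.
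They promote canonical base convergence to metric convergence.
We shall promote logic convergence to canonical base convergence, and this will supply the missing uniform continuity.

\medskip

Section~\ref{sec:Types} sets up the two topologies for a single stable function, a type being identified with its definition:
\begin{enumerate}
\item The logic topology is that of pointwise convergence of definitions.
  It is compact, so fixed point theorems apply to it.
\item The canonical base topology is that of uniform convergence of definitions.
  It is the one in which we need our estimates.
\end{enumerate}
In Section~\ref{sec:Continuity} we find an average of types which is fixed by all infinitesimal translations.
Its orbit is continuous in the first topology, and hence in the second.

In Section~\ref{sec:QuasiNorms} we average over dilations as well, and obtain a linear criterion for embeddability.
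\begin{thm*}
  A Banach space embeds coarsely into a superstable metric space if and only if it embeds uniformly into one, if and only if it admits an equivalent superstable quasi-norm.
\end{thm*}

Section~\ref{sec:Lp} carries the argument of Krivine \& Maurey over from norms to quasi-norms.
The pieces are assembled in Section~\ref{sec:Kalton}, where it turns out that a single pair of scales is all that is needed.
\begin{thm*}
  Let $X$ be an infinite-dimensional Banach space, $Y$ a superstable metric space, and $f\colon X \to Y$ any map such that, for some $0 < r < R$,
  \begin{gather*}
    \sup_{\|x-y\| \leq r} d\bigl( f(x),f(y) \bigr) < \inf_{\|x-y\| \geq R} d\bigl( f(x),f(y) \bigr).
  \end{gather*}
  Then there is $1 \leq p < \infty$ such that $X$ contains an $(R/r+\varepsilon)$-isomorphic copy of $\ell_p$ for every $\varepsilon > 0$.
\end{thm*}

\medskip

Banach spaces are real, and $B_s$ denotes the closed ball of radius $s$ around $0$.
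The word ``superstable'' always has Raynaud's meaning, which corresponds to stability of a formula in continuous logic and not to superstability of a theory.
No model theory is required for the proofs.

Several of our tools are old, and we indicate their origin as we go.
In particular, Theorem~\ref{thm:Continuous} is in substance a decomposition theorem of de Leeuw \& Glicksberg \cite{dLG}, and the reduction to a translation-invariant function is due to Raynaud and, for coarse maps, to Braga \& Swift.
For background on non-linear embeddings and stable spaces see Baudier \& Lancien \cite{BL}.

\section{Stable functions, types and canonical bases}
\label{sec:Types}

Let $I$ and $J$ be sets and $\varphi\colon I \times J \to \bR$ a bounded function.
An \emph{array of $\varphi$} is a function on $\bN \times \bN$ of the form $(i,j) \mapsto \varphi(a_i,b_j)$.
We let $\cA(\varphi)$ denote the closure of the set of all arrays of $\varphi$ in the product space $\bR^{\bN \times \bN}$.
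It is compact and metrisable.

\begin{dfn}
  The function $\varphi$ is \emph{stable} if
  \begin{gather*}
    \lim_i \lim_j \varphi(a_i,b_j) = \lim_j \lim_i \varphi(a_i,b_j)
  \end{gather*}
  whenever both sides exist (equivalently, if this always holds for limits along ultrafilters).
  It is \emph{superstable} if every member of $\cA(\varphi)$ is a stable function on $\bN \times \bN$.
\end{dfn}

Both properties survive composition with a continuous function $\bR \to \bR$.
The next fact combines Grothendieck's criterion \cite{Grothendieck} with Krein's theorem on convex hulls.

\begin{fct}
  \label{fct:Grothendieck}
  The function $\varphi$ is stable if and only if $\{\varphi(a,\cdot) : a \in I\}$ is relatively weakly compact in $\ell_\infty(J)$.
  In this case its closed convex hull $K_\varphi$ is weakly compact.
\end{fct}

Assume that $\varphi$ is stable.
A \emph{$\varphi$-type} is a pointwise limit of functions $\varphi(a,\cdot)$.
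Thus we identify a type with its definition, or what amounts to the same, with its canonical base (see \cite{BYGrothendieck} for this point of view).
Members of $K_\varphi$ may be thought of as averages of types.
Following \cite{BBH}, we equip $K_\varphi$ with the \emph{logic topology}, that of pointwise convergence on $J$, and with the \emph{canonical base topology}, given by the norm of $\ell_\infty(J)$.
By compactness, the logic topology on $K_\varphi$ is the weak topology.
The canonical base topology is usually strictly stronger, but the two are related by the following result.

\begin{fct}[Namioka \cite{Namioka}]
  \label{fct:Namioka}
  In a Banach space, every non-empty subset of a weakly compact set has non-empty relatively weakly open subsets of arbitrarily small diameter.
\end{fct}

\begin{lem}
  \label{lem:Promote}
  Let $\varphi$ be stable, $Z$ a topological space and $F\colon Z \to K_\varphi$ continuous for the logic topology.
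  Then for every $\varepsilon > 0$, every non-empty open $O \subseteq Z$ has a non-empty open subset whose image has diameter at most $\varepsilon$ in $\ell_\infty(J)$.
\end{lem}
\begin{proof}
  Apply Fact~\ref{fct:Namioka} to $F(O)$ and take the inverse image in $O$.
\end{proof}

We shall also need to know that stability is preserved by integration.
Versions of this appear in \cite{KM,Raynaud} for Bochner spaces and in \cite{BK} for randomisations.

\begin{lem}
  \label{lem:Average}
  \begin{enumerate}
  \item Let $(\Omega,\mu)$ be a probability space and $(A_\omega)_{\omega \in \Omega}$ a uniformly bounded family of stable functions on $\bN \times \bN$, with each $A_\omega(i,j)$ measurable in $\omega$.
    Then $A = \int A_\omega \, d\mu$ is stable.
  \item If $\varphi$ is superstable, then every member of $\cconv \cA(\varphi)$ is stable.
  \end{enumerate}
\end{lem}
\begin{proof}
  Every member of $\cconv \cA(\varphi)$ is the barycentre of a probability measure on the compact set $\cA(\varphi)$, so the second item follows from the first.

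  If $A$ is not stable then, after re-indexing, its two iterated limits exist and differ.
  Let $e_{ij} \in L_2(\mu)$ be the function $\omega \mapsto A_\omega(i,j)$.
  Passing to sub-sequences, we may assume that the following weak limits exist:
  \begin{gather*}
    u_i = \lim_j e_{ij}, \qquad u = \lim_i u_i, \qquad v_j = \lim_i e_{ij}, \qquad v = \lim_j v_j.
  \end{gather*}
  The iterated limits of $A$ are then $\int u \, d\mu$ and $\int v \, d\mu$.

  Apply Mazur's lemma to the vectors $\bigl( u_i, (2^{-j} e_{ij})_j \bigr)$, which converge weakly in a Hilbert sum of copies of $L_2(\mu)$, and pass to an almost everywhere convergent sub-sequence.
  This gives finitely supported probability vectors $\lambda_n$ such that, almost everywhere, $\sum_i \lambda_n(i) u_i \to u$ and $\sum_i \lambda_n(i) e_{ij} \to v_j$ for all $j$.
  In the same way we get $\kappa_m$ such that, almost everywhere, $\sum_j \kappa_m(j) v_j \to v$ and $\sum_j \kappa_m(j) e_{ij} \to u_i$ for all $i$.
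  For almost every $\omega$, the function
  \begin{gather*}
    (n,m) \mapsto \sum_{i,j} \lambda_n(i) \kappa_m(j) A_\omega(i,j)
  \end{gather*}
  therefore has iterated limits $u(\omega)$ and $v(\omega)$.
  It is stable, by Fact~\ref{fct:Grothendieck} applied once in each variable.
  Hence $u = v$ almost everywhere, a contradiction.
\end{proof}

\begin{dfn}
  A metric space $(Y,d)$ is \emph{superstable} if $\min(d,c)$ is superstable on $Y \times Y$ for every $c > 0$.

  A real function $g$ on a Banach space $X$ is \emph{(super)stable} if $g(x-y)$ is bounded and (super)stable on $X \times X$.
  It is \emph{locally (super)stable} if this holds on $B_s \times B_s$ for every $s$.
\end{dfn}

Notice that no continuity or measurability is required of $g$.

\begin{lem}
  \label{lem:Local}
  A locally (super)stable function which is constant outside some ball is (super)stable.
\end{lem}
\begin{proof}
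  We treat the superstable case; for the stable one, take the points below to be independent of $k$.
  Say that $g = c$ outside $B_s$, and assume that $A(i,j) = \lim_k g(a_i^k - b_j^k)$ is not stable.
  After re-indexing, its iterated limits exist and differ, and by symmetry we may assume that $\lim_i \lim_j A(i,j) \neq c$.
  Discarding finitely many rows and then finitely many columns, we have $\lim_j A(i,j) \neq c$ for all $i$ and $A(0,j) \neq c$ for all $j$.
  Translating, we may assume that $a_0^k = 0$.

  For each $j$ we now have $b_j^k \in B_s$ for large $k$.
  For each $i$ there is $j$ with $A(i,j) \neq c$, so $a_i^k \in B_{2s}$ for large $k$.
  Thus $A$ does not change if we replace the points lying outside $B_{2s}$ with $0$.
  This contradicts superstability on $B_{2s} \times B_{2s}$.
\end{proof}

\begin{rmk}
  \label{rmk:Raynaud}
  A superstable Banach space $Y$ is a superstable metric space.
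  Indeed, every limit of arrays of $\|x-y\|$ on a ball is an array of the norm on a ball of an ultrapower of $Y$.
  So the norm is locally superstable, and Lemma~\ref{lem:Local} applies to $\min(\|\cdot\|,c)$.
\end{rmk}

\section{Infinitesimal translations and continuity of canonical bases}
\label{sec:Continuity}

Let $X$ be a Banach space.
For $h \in X$ let $T_h$ denote the isometry of $\ell_\infty(X)$ given by $(T_h v)(x) = v(x+h)$.
A function $v$ is uniformly continuous precisely when $T_h v \to v$ in norm as $h \to 0$.
For a type, or an average of types, this is a statement about convergence of canonical bases.

The following theorem goes back to de Leeuw \& Glicksberg \cite{dLG}, who extract a continuous part from a weakly almost periodic function on a group made discrete.
We give a proof of the form we need.
Its last step is Megrelishvili's argument \cite{Megrelishvili} that the weak and strong topologies agree on orbits.

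\begin{thm}
  \label{thm:Continuous}
  Let $g\colon X \to \bR$ be (super)stable.
  Then there is a uniformly continuous (super)stable function $\tilde g$ which belongs to
  \begin{gather*}
    K_\varepsilon = \cconv \, \bigl\{ T_h g : \|h\| \leq \varepsilon \bigr\} \subseteq \ell_\infty(X)
  \end{gather*}
  for every $\varepsilon > 0$.
\end{thm}
\begin{proof}
  Let $K$ be the closed convex hull of all translates of $g$.
  This is $K_\varphi$ for the stable function $\varphi(h,x) = g(x+h)$, so it is weakly compact, and it is invariant under translations.

  For an ultrafilter $\cU$ on $X$ converging to $0$, define $(T_\cU v)(x) = \lim_{h,\cU} v(x+h)$.
  This is a linear contraction of $\ell_\infty(X)$, so it is weakly continuous, and it commutes with each $T_h$.
  For $v \in K$, the function $T_\cU v$ belongs to $K$ and is the weak limit of $T_h v$ along $\cU$, since the logic and weak topologies agree on $K$.
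  If $\cV$ is another such ultrafilter then, taking weak limits,
  \begin{gather*}
    T_\cV T_\cU v = \lim_{h,\cU} T_\cV T_h v = \lim_{h,\cU} T_h T_\cV v = T_\cU T_\cV v, \qquad v \in K.
  \end{gather*}

  The set $K_0 = \bigcap_{\varepsilon > 0} K_\varepsilon$ is non-empty, convex and weakly compact.
  Since $T_h K_\varepsilon \subseteq K_{2\varepsilon}$ for $\|h\| \leq \varepsilon$, each $T_\cU$ maps $K_0$ into itself.
  By the Markov--Kakutani theorem, the $T_\cU$ have a common fixed point $\tilde g \in K_0$.
  This means that $T_h \tilde g \to \tilde g$ in the logic topology as $h \to 0$.
  Translating, the map $h \mapsto T_h \tilde g$ is continuous from $X$ to $K$ with the logic topology.

  Given $\varepsilon > 0$, Lemma~\ref{lem:Promote} provides a non-empty open set $O \subseteq X$ such that
  \begin{gather*}
    \| T_{h-k} \tilde g - \tilde g \|_\infty = \| T_h \tilde g - T_k \tilde g \|_\infty \leq \varepsilon, \qquad h,k \in O.
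  \end{gather*}
  As $O - O$ is a neighbourhood of $0$, the function $\tilde g$ is uniformly continuous.

  The translates of $\tilde g$ lie in $K$, so $\tilde g$ is stable by Fact~\ref{fct:Grothendieck}.
  Finally, every array of $\tilde g(x-y)$ lies in the closed convex hull of the arrays of $g(x-y)$.
  If $g$ is superstable, then so is $\tilde g$ by Lemma~\ref{lem:Average}.
\end{proof}

\begin{exm}
  Let $g$ be the characteristic function of $X \smallsetminus \{0\}$, corresponding to the discrete metric.
  As $h \to 0$ with $h \neq 0$, the realised types $T_h g$ converge to the constant $1$ in the logic topology, while their canonical bases remain at distance one from it.
  Here $\tilde g = 1$.
  It is only along the orbit of $\tilde g$, and not along that of $g$, that the theorem gives convergence.
\end{exm}

\begin{exm}
  Types alone do not suffice.
  Let $\chi$ be a discontinuous character of $\bR$ and $g = |\chi - 1|$.
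  The types are the functions $|\zeta \chi - 1|$ with $|\zeta| = 1$, and none of them is continuous.
  Their average over $\zeta$ is constant.
\end{exm}

\section{Stable quasi-norms and a criterion for embeddability}
\label{sec:QuasiNorms}

In both examples, everything was lost in passing from $g$ to $\tilde g$.
This cannot happen when $g$ separates small vectors from large ones, and in that case we can make the function homogeneous as well.

\begin{dfn}
  By an \emph{equivalent quasi-norm} on a Banach space $X$ we mean a function $N\colon X \to \bR$ which is uniformly continuous on balls and satisfies
  \begin{gather*}
    N(\lambda x) = |\lambda| N(x), \qquad c \|x\| \leq N(x) \leq C \|x\|
  \end{gather*}
  for some $0 < c \leq C$.
  We call it a \emph{(super)stable} quasi-norm if it is locally (super)stable.
\end{dfn}

\begin{prp}
  \label{prp:QuasiNorm}
  Let $g\colon X \to \bR$ be (super)stable, let $0 < r < R$ and $a < b$, and assume that $g(x) \leq a$ for $\|x\| \leq r$ and $g(x) \geq b$ for $\|x\| \geq R$.
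  Then $X$ admits an equivalent (super)stable quasi-norm $N$ with
  \begin{gather}
    \label{eq:Bounds}
    \|x\|/R \leq N(x) \leq \|x\|/r.
  \end{gather}
\end{prp}
\begin{proof}
  Let $\tilde g$ be as in Theorem~\ref{thm:Continuous}.
  Since it belongs to every $K_\varepsilon$, we have $\tilde g(x) \leq a$ for $\|x\| < r$ and $\tilde g(x) \geq b$ for $\|x\| > R$.
  Composing with a continuous function, we obtain a uniformly continuous (super)stable $u\colon X \to [0,1]$ which equals $0$ for $\|x\| < r$ and $1$ for $\|x\| > R$.
  Define
  \begin{gather*}
    N(x) = \frac12 \int_{\bR} u(tx) \, \frac{dt}{t^2}.
  \end{gather*}
  A change of variable gives $N(\lambda x) = |\lambda| N(x)$.
  The function $u(tx)$ vanishes for $|t| < r/\|x\|$ and equals $1$ for $|t| > R/\|x\|$, which gives \eqref{eq:Bounds}.

  For $x \in B_{2s}$ we may restrict the integral to $|t| \geq r/2s$, a set of finite measure for $dt/t^2$.
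  On $B_{2s}$, therefore, $N$ is the uniform limit as $L \to \infty$ of the integrals over $r/2s \leq |t| \leq L$, each of which is uniformly continuous.
  Also, up to a factor depending only on $s$ and $r$, the function $N(x-y)$ on $B_s \times B_s$ is an average of the functions $u(tx-ty)$.
  It is (super)stable by Lemma~\ref{lem:Average}.
\end{proof}

\begin{ntn}
  For a map $f$ from a Banach space $X$ to a metric space, we write
  \begin{gather*}
    \omega_f(t) = \sup_{\|x-y\| \leq t} d\bigl( f(x),f(y) \bigr), \qquad
    \rho_f(t) = \inf_{\|x-y\| \geq t} d\bigl( f(x),f(y) \bigr).
  \end{gather*}
  Thus $f$ is a \emph{coarse embedding} if $\omega_f$ is finite and $\rho_f(t) \to \infty$ as $t \to \infty$.
  It is a \emph{uniform embedding} if $\rho_f(t) > 0$ for all $t > 0$ and $\omega_f(t) \to 0$ as $t \to 0$.
\end{ntn}

\begin{cor}
  \label{cor:Gap}
  Let $X \neq 0$ be a Banach space, $Y$ a superstable metric space and $f\colon X \to Y$ a map with $\omega_f(r) < \rho_f(R)$, where $0 < r < R$.
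  Then $X$ admits an equivalent superstable quasi-norm satisfying \eqref{eq:Bounds}.
\end{cor}
\begin{proof}
  We average over translations, as in \cite[Section~3]{BS}.
  Let $a = \omega_f(r)$, $b = \rho_f(R)$ and $\varphi = \min(d,b)$.
  The additive group of $X$ is abelian, so there is a translation-invariant mean $m$ on $\ell_\infty(X)$.
  Let $g(x) = m_z \, \varphi\bigl( f(z+x),f(z) \bigr)$.
  Then $g(x) \leq a$ for $\|x\| \leq r$ and $g(x) = b$ for $\|x\| \geq R$.
  By invariance,
  \begin{gather*}
    g(x-y) = m_z \, \varphi\bigl( f(z+x),f(z+y) \bigr),
  \end{gather*}
  so every array of $g(x-y)$ lies in $\cconv \cA(\varphi)$.
  By Lemma~\ref{lem:Average}, $g$ is superstable, and Proposition~\ref{prp:QuasiNorm} applies.
\end{proof}

To go back from a quasi-norm to a metric we must repair the triangle inequality.
The next lemma is an unbounded variant of the correction procedure of Ben Yaacov, Berenstein \& Ferri \cite[Section~2]{BBF}.

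\begin{lem}
  \label{lem:Metric}
  Let $N$ be an equivalent quasi-norm on $X$.
  Then there is an increasing homeomorphism $\Psi$ of $[0,\infty)$ such that $\Psi\bigl( N(x-y) \bigr)$ is a metric.
\end{lem}
\begin{proof}
  Let $v = \log(1+N)$.
  Since $N$ is equivalent to the norm, there is $L \geq 1$ such that $v(x+h) \leq v(x) + v(h) + L$ for all $x,h$.
  If $w$ is the modulus of continuity of $N$ on $B_2$, then homogeneity gives $|N(x+h) - N(x)| \leq \max(1,\|x\|) \, w(\|h\|)$ for $\|h\| \leq 1$.
  It follows that
  \begin{gather*}
    \eta(s) = \sup \, \bigl\{ v(x+h) - v(x) : x \in X, \ v(h) \leq s \bigr\}
  \end{gather*}
  tends to $0$ with $s$.
  Choose $1 = s_0 > s_1 > \cdots$, tending to $0$, such that $\eta(s_n) \bigl( 1 + \sum_{m<n} 1/s_m \bigr) \leq (2/3)^n$ for $n \geq 1$, and put
  \begin{gather*}
    \Theta(s) = s + L \sum_{m \geq 0} (2/3)^m \min(s/s_m, 1).
  \end{gather*}
  We claim that $\Theta \circ v$ is sub-additive, so $\Psi(t) = \Theta\bigl( \log(1+t) \bigr)$ will do.

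  We may assume that $0 < v(h) \leq v(x)$, and need to bound $\Delta = \Theta(v(x+h)) - \Theta(v(x))$ by $\Theta(v(h))$.
  The terms of the series with $s_m \leq v(h)$ are already maximal at $v(x)$, so they make no positive contribution to $\Delta$.
  If $v(h) \geq s_1$, then $\Delta \leq v(h) + 2L \leq \Theta(v(h))$.
  Otherwise $s_{n+1} \leq v(h) < s_n$ for some $n \geq 1$, and
  \begin{gather*}
    \Delta \leq \eta(s_n) + L \sum_{m<n} \frac{\eta(s_n)}{s_m} + L (2/3)^n \leq 2L(2/3)^n \leq \Theta(v(h)).
    \qedhere
  \end{gather*}
\end{proof}

\begin{thm}
  \label{thm:Criterion}
  For a Banach space $X \neq 0$, the following are equivalent:
  \begin{enumerate}
  \item $X$ embeds coarsely into a superstable metric space.
  \item $X$ embeds uniformly into a superstable metric space.
  \item Some map $f$ from $X$ to a superstable metric space satisfies $\omega_f(r) < \rho_f(R)$ for some $0 < r < R$.
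  \item $X$ admits an equivalent superstable quasi-norm.
  \item $X$ admits a translation-invariant superstable metric which is both uniformly and coarsely equivalent to the norm.
  \end{enumerate}
\end{thm}
\begin{proof}
  Clearly (v) implies (i) and (ii), and each of these implies (iii).
  Corollary~\ref{cor:Gap} shows that (iii) implies (iv).
  Given $N$ as in (iv), take the metric $\Psi\bigl( N(x-y) \bigr)$ of Lemma~\ref{lem:Metric}.
  It is uniformly and coarsely equivalent to the norm.
  Each $\min(\Psi \circ N, c)$ is locally superstable and constant outside a ball, so it is superstable by Lemma~\ref{lem:Local}.
  This proves (v).
\end{proof}

The criterion may fail for a space which is itself stable.

\begin{exm}
  Let $1 \leq q < \infty$, $q \neq 2$.
  The Schatten class $S_q$ is stable \cite{Arazy}, although the usual norm of a non-commutative $L_q$-space need not be \cite{Marcolino}.
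  We claim that $S_q$ admits no equivalent superstable quasi-norm $N$.

  Assume otherwise.
  For a real $2^n \times 2^n$ matrix $x$, let $N_n(x)$ be the average of $N(2^{-n/q} U x V)$ over orthogonal matrices $U$ and $V$.
  This depends only on the singular values of $x$.
  Along a suitable sub-sequence of $n$, for every $k$, the value of $N_n$ at orthogonal projections of rank $2^{n-k}$ has a limit $\gamma_k$, and $c 2^{-k/q} \leq \gamma_k \leq C 2^{-k/q}$.

  Fix $k$, write $M_{2^n} = M_{2^k} \otimes M_2^{\otimes (n-k)}$, and let $e \in M_{2^k}$ be a rank one orthogonal projection.
  For $i,j < n-k$, let $a_i$ and $b_j$ be the elementary tensors with first factor $e$, where $a_i$ has $\bigl( \begin{smallmatrix} 0&1\\1&0 \end{smallmatrix} \bigr)$ in the $i$th copy of $M_2$, $b_j$ has $\bigl( \begin{smallmatrix} 1&0\\0&-1 \end{smallmatrix} \bigr)$ in the copies $0,\ldots,j$, and the remaining factors are identities.
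  For larger indices let them be zero.
  If $i \leq j < n-k$, they anticommute, and $|a_i - b_j|$ is $\sqrt 2$ times a projection of rank $2^{n-k}$.
  If $j < i < n-k$, they commute, and $|a_i - b_j|$ is twice a projection of rank $2^{n-k-1}$.
  The limit of the arrays $N_n(a_i - b_j)$ is stable by Lemma~\ref{lem:Average}, so $\sqrt2 \gamma_k = 2 \gamma_{k+1}$.
  Hence $\gamma_k = 2^{-k/2} \gamma_0$, which is impossible for $q \neq 2$.
\end{exm}

\section{Types for a stable quasi-norm and copies of $\ell_p$}
\label{sec:Lp}

Raynaud \cite[Théorème~4.1]{Raynaud} finds an isomorphic copy of $\ell_p$ from a translation-invariant stable metric which is uniformly equivalent to the norm.
Together with Theorem~\ref{thm:Criterion}, this already answers Kalton's question.
To obtain the constant $R/r$, and a self-contained proof, we work with the quasi-norm instead.
The argument of this section is that of Krivine \& Maurey \cite{KM}.
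We write it out because $N$ need not be convex.

Fix a separable infinite-dimensional Banach space $X$ and an equivalent stable quasi-norm $N$.
For $a \in X$ let $\tp(a)$ be the function $x \mapsto N(x+a)$.
A \emph{type} is a pointwise limit $\sigma = \lim \tp(a_n)$, where $(a_n)$ is a bounded sequence, which is said to \emph{define} $\sigma$.
We write $|\sigma| = \sigma(0)$, and call $\sigma$ \emph{non-zero} if $|\sigma| > 0$.
The types with $|\sigma| \leq s$ are uniformly bounded and uniformly equicontinuous on each ball.
Hence the logic (pointwise) topology on the space $\cS$ of all types is metrisable, and each set $\{|\sigma| \leq s\}$ is compact.

\begin{ntn}
  For sequences of types we write $\sigma_n \approx \tau_n$ if $\sigma_n - \tau_n \to 0$ uniformly on each ball.
  Thus $\sigma_n \approx \sigma$ is convergence of canonical bases, while $\sigma_n \to \sigma$ will denote logic convergence.
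\end{ntn}

If $(a_n)$ defines $\sigma$ and $(b_m)$ defines $\tau$, we let
\begin{gather*}
  (\lambda \cdot \sigma)(x) = \lim_n N(x + \lambda a_n), \qquad
  (\sigma * \tau)(x) = \lim_n \tau(x + a_n) = \lim_m \sigma(x + b_m).
\end{gather*}
For $\lambda \neq 0$ the dilation $\lambda \cdot \sigma$ is the function $|\lambda| \sigma(x/\lambda)$, so it is well defined and respects both kinds of convergence.

\begin{lem}
  \label{lem:Convolution}
  Convolution is well defined, commutative, associative and separately continuous for the logic topology, and dilations distribute over it.
  If $\sigma_n \approx \tau_n$ and $\sup |\pi_n| < \infty$, then $\sigma_n * \pi_n \approx \tau_n * \pi_n$.
\end{lem}
\begin{proof}
  By stability, $\lim_{n,\cU} \tau(x + a_n) = \lim_{m,\cV} \sigma(x + b_m)$ for all non-principal ultrafilters $\cU$ and $\cV$.
  The left side does not depend on $(b_m)$ or $\cV$, and the right side does not depend on $(a_n)$ or $\cU$.
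  So both ordinary limits exist, and depend only on $\sigma$ and $\tau$.
  The result is a type, being an iterated limit of the $\tp(a_n + b_m)$, and commutativity and distributivity are clear.

  We have just seen that $\sigma * \tp(b_m) \to \sigma * \tau$ whenever $\tp(b_m) \to \tau$.
  Since realised types are dense and $\cS$ is metrisable, a diagonal argument shows that $\tau \mapsto \sigma * \tau$ is continuous.
  Associativity holds for realised types, and extends by separate continuity.
  Finally, if $(c_l)$ defines $\pi$, then $(\sigma * \pi - \tau * \pi)(x) = \lim_l (\sigma - \tau)(x + c_l)$, and $\limsup \|c_l\|$ is bounded by a constant multiple of $|\pi|$.
  The last assertion follows.
\end{proof}

Say that $\sigma$ is \emph{symmetric} if $(-1) \cdot \sigma = \sigma$.
Non-zero symmetric types exist: take $\tau * ((-1) \cdot \tau)$, where $\tau$ is defined by a separated sequence.
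For $t = (t_0,\ldots,t_k,0,\ldots) \in c_{00}$ we write
\begin{gather*}
  \sigma[t] = (t_0 \cdot \sigma) * \cdots * (t_k \cdot \sigma).
\end{gather*}

\begin{lem}
  \label{lem:Eigenvector}
  Let $\sigma$ be a non-zero symmetric type.
  \begin{enumerate}
  \item The function $t \mapsto |\sigma[t]|$ is equivalent to a norm $\tn{\cdot}$ on $c_{00}$ which is invariant under permutations and changes of sign.
    If $t^n$ and $s^n$ are bounded for this norm and $\tn{t^n - s^n} \to 0$, then $\sigma[t^n] \approx \sigma[s^n]$.
  \item For every $\alpha > 0$ there are $\beta \geq 0$ and $t^n \in c_{00}$ with $\tn{t^n} = 1$, such that the types $\tau_n = \sigma[t^n]$ satisfy
    \begin{gather}
      \label{eq:Approx}
      \tau_n * (\alpha \cdot \tau_n) \approx \beta \cdot \tau_n.
    \end{gather}
  \end{enumerate}
\end{lem}
\begin{proof}
  Let $(a_n)$ define $\sigma$ and let $\cU$ be a non-principal ultrafilter.
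  Then
  \begin{gather*}
    \sigma[t](x) = \lim_{n_0,\cU} \cdots \lim_{n_k,\cU} N\Bigl( x + \sum_i t_i a_{n_i} \Bigr).
  \end{gather*}
  The same iterated limit of $\| \sum t_i a_{n_i} \|$ is a semi-norm equivalent to $|\sigma[t]|$.
  Since $|\sigma[t]|$ is invariant under permutations and changes of sign, the supremum of this semi-norm over all such transformations of $t$ is still equivalent to it.
  It is a norm because $\sigma$ is non-zero, and we call it $\tn{t}$.
  The rest of (i) follows from the displayed formula and the uniform continuity of $N$ on balls.

  For (ii), complete the space of finitely supported complex sequences $z$ in the norm $\tn{\,|z|\,}$.
  On this space the operator $S$ given by $S e_i = e_{2i} + \alpha e_{2i+1}$ is bounded, and $|Sz| = S|z|$.
  A boundary point $\zeta$ of its spectrum is an approximate eigenvalue, so there are finitely supported unit vectors $z^n$ with $S z^n - \zeta z^n \to 0$.
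  Let $\beta = |\zeta|$ and $t^n = |z^n|$.
  Coordinate-wise we have $|S t^n - \beta t^n| \leq |S z^n - \zeta z^n|$, so $\tn{S t^n - \beta t^n} \to 0$.
  By (i), $\sigma[S t^n] \approx \sigma[\beta t^n]$, which is \eqref{eq:Approx}.
\end{proof}

We cannot simply pass to a logic limit in \eqref{eq:Approx}, since convolution is not jointly continuous.
Once again we need the canonical bases to converge.

\begin{prp}
  \label{prp:LpType}
  There are $1 \leq p \leq \infty$ and a type $\sigma$ with $|\sigma| = 1$ such that $\sigma[t] = \|t\|_p \cdot \sigma$ for all $t \in c_{00}$.
\end{prp}
\begin{proof}
  A \emph{conic class} is a closed set of symmetric types which has a non-zero member and is closed under dilations and convolution.
  Every conic class meets the compact set $\{|\sigma| = 1\}$, so by Zorn's lemma there is a minimal one, $\cC$.

  The set $O = \{\sigma \in \cC : 0 < |\sigma| < 2\}$ is open in $\cC$ and locally compact.
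  For each $k \geq 1$, restriction to $B_k$ maps $O$ continuously into $K_\varphi$, where $\varphi(a,x) = N(x+a)$ on $\{N < 2\} \times B_k$.
  By Lemma~\ref{lem:Promote}, the open subsets of $O$ whose image has diameter at most $1/k$ have dense union.
  By Baire's theorem some $\sigma \in O$ lies in all these unions.
  For this $\sigma$,
  \begin{gather}
    \label{eq:Continuity}
    \tau_n \in \cC \ \text{ and } \ \tau_n \to \sigma \qquad \Longrightarrow \qquad \tau_n \approx \sigma.
  \end{gather}
  This property is preserved by dilation, so we may assume that $|\sigma| = 1$.

  Fix $\alpha > 0$ and let $\beta$ be given by Lemma~\ref{lem:Eigenvector}.
  Let $\cC'$ consist of the logic limits of sequences in $\cC$ which satisfy \eqref{eq:Approx}.
  It is closed, by a diagonal argument, and closed under dilations.
  It has a non-zero member by Lemma~\ref{lem:Eigenvector} and compactness.
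  Assume that $\tau_n \to \tau$ and $\pi_n \to \pi$ are two sequences in $\cC$ satisfying \eqref{eq:Approx}.
  By Lemma~\ref{lem:Convolution}, the sequence $\tau_n * \pi_{m(n)}$ satisfies \eqref{eq:Approx} whenever $m(n) \to \infty$, and it converges to $\tau * \pi$ if $m(n)$ grows fast enough.
  Thus $\cC'$ is a conic class, and $\cC' = \cC$.
  In particular, some sequence in $\cC$ satisfying \eqref{eq:Approx} converges to $\sigma$.
  By \eqref{eq:Continuity} and Lemma~\ref{lem:Convolution}, $\sigma * (\alpha \cdot \sigma) = \beta \cdot \sigma$.

  Since $\alpha$ was arbitrary and $\sigma$ is symmetric, induction gives $\sigma[t] = \nu(t) \cdot \sigma$ for all $t$, where $\nu(t) = |\sigma[t]|$.
  It remains to identify $\nu$.
  If $t \otimes s$ enumerates the products $t_i s_j$, then $\nu(t \otimes s) = \nu(t) \nu(s)$.
  In particular, if $c_n$ is the value of $\nu$ on a sequence of $n$ ones, then $c_{nm} = c_n c_m$.
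  By Lemma~\ref{lem:Eigenvector}(i) there is $L$ such that $c_n \leq L c_m$ for $n \leq m$, and $L^{-1} \leq c_n \leq Ln$.
  Write $c_2 = 2^\theta$.
  Placing $n^k$ between consecutive powers of two and letting $k \to \infty$, we get $c_n = n^\theta$, and $0 \leq \theta \leq 1$.

  If $\theta > 0$, let $p = 1/\theta$.
  For positive integers $n_i$ and $t = (n_0^\theta,\ldots,n_k^\theta)$, the type $\sigma[t]$ is a convolution of $\sum n_i$ copies of $\sigma$, so $\nu(t) = \|t\|_p$.
  By homogeneity, symmetry and continuity this holds for all $t$.
  If $\theta = 0$, then $\tn{\cdot}$, and hence $\nu$, is equivalent to $\|\cdot\|_\infty$.
  Applying this to $t^{\otimes k}$ and taking $k$th roots gives $\nu = \|\cdot\|_\infty$.
\end{proof}

We can now extract the desired sub-sequence from any sequence defining $\sigma$.

\begin{thm}
  \label{thm:Lp}
  Let $N$ be an equivalent stable quasi-norm on an infinite-dimensional Banach space $X$.
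  Then there is $1 \leq p < \infty$ such that for every $\varepsilon > 0$ some sequence $(x_i)$ in $X$ satisfies
  \begin{gather*}
    (1-\varepsilon) \|t\|_p \leq N\Bigl( \sum_i t_i x_i \Bigr) \leq (1+\varepsilon) \|t\|_p, \qquad t \in c_{00}.
  \end{gather*}
\end{thm}
\begin{proof}
  We may assume that $X$ is separable.
  Let $p$ and $\sigma$ be as in Proposition~\ref{prp:LpType}, and let $(a_n)$ define $\sigma$.
  Assume that $x_i$ has been chosen for $i < k$.
  For $t_0,\ldots,t_k,s \in [-1,1]$ and $y = \sum_{i<k} t_i x_i$ we have
  \begin{gather*}
    \lim_n \, (s \cdot \sigma)(y + t_k a_n) = \bigl( (t_k \cdot \sigma) * (s \cdot \sigma) \bigr)(y) = \bigl( \|(t_k,s)\|_p \cdot \sigma \bigr)(y).
  \end{gather*}
  The expressions under the limit are equicontinuous functions on $[-1,1]^{k+2}$, so the convergence is uniform.
  Let $x_k = a_n$, with $n$ so large that the error is at most $2^{-k-1} \varepsilon$.

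  Now let $t \in c_{00}$ with $\|t\|_p = 1$, and put
  \begin{gather*}
    F_k = \bigl( \|(t_i)_{i \geq k}\|_p \cdot \sigma \bigr) \Bigl( \sum_{i<k} t_i x_i \Bigr).
  \end{gather*}
  Then $F_0 = 1$, $|F_{k+1} - F_k| \leq 2^{-k-1} \varepsilon$, and $F_k = N(\sum t_i x_i)$ for large $k$.
  This proves the inequalities.

  Assume finally that $p = \infty$, and take $\varepsilon < 1/3$.
  The sequences $x_i$ and $y_j = x_0 + \cdots + x_j$ are bounded, and $N(x_i + y_j)$ is at least $2 - 2\varepsilon$ for $i \leq j$ and at most $1 + \varepsilon$ for $i > j$.
  This contradicts stability.
\end{proof}

\section{The answer to Kalton's problem}
\label{sec:Kalton}

It only remains to combine the last two sections.

\begin{thm}
  \label{thm:Main}
  Let $X$ be an infinite-dimensional Banach space, $Y$ a superstable metric space and $f\colon X \to Y$ a map with $\omega_f(r) < \rho_f(R)$, where $0 < r < R$.
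  Then there is $1 \leq p < \infty$ such that $X$ contains an $(R/r + \varepsilon)$-isomorphic copy of $\ell_p$ for every $\varepsilon > 0$.
\end{thm}
\begin{proof}
  By Corollary~\ref{cor:Gap}, $X$ admits an equivalent stable quasi-norm $N$ with $r N(x) \leq \|x\| \leq R N(x)$.
  By Theorem~\ref{thm:Lp} there is $1 \leq p < \infty$ such that, for every $\delta > 0$, some sequence $(x_i)$ satisfies
  \begin{gather*}
    (1-\delta) r \|t\|_p \leq \Bigl\| \sum_i t_i x_i \Bigr\| \leq (1+\delta) R \|t\|_p, \qquad t \in c_{00}.
    \qedhere
  \end{gather*}
\end{proof}

\begin{rmk}
  The constant $R/r$ cannot be improved by any factor less than one, even when it is large.
  Call the \emph{distortion} of an equivalent norm on a subspace of $\ell_2$ the ratio of its supremum to its infimum on the Hilbert unit sphere of that subspace.
  Let $D$ be the infimum of its distortions on infinite-dimensional subspaces.
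  By Odell \& Schlumprecht \cite{OS}, the norm can be chosen so that $D$ is as large as we wish.
  Let $X$ be an infinite-dimensional closed subspace, with the new norm, on which the distortion is less than $D + \varepsilon$.
  Then the inclusion $X \to \ell_2$ satisfies the hypothesis of Theorem~\ref{thm:Main} with $R/r < D + \varepsilon$.
  On the other hand, if a subspace of $X$ is $D'$-isomorphic to $\ell_p$, then $p = 2$.
  By the spectral theorem, two equivalent Hilbert norms are as nearly proportional as we like on some infinite-dimensional subspace, so $D' \geq D$.
\end{rmk}

Kalton's problem is the following special case.

\begin{cor}[Answer to {\cite[Problem~6.6]{Kalton}}]
  \label{cor:Kalton}
  If a Banach space $X$ embeds coarsely into a superstable Banach space, then every infinite-dimensional closed subspace of $X$ contains an isomorphic copy of $\ell_p$ for some $1 \leq p < \infty$.
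\end{cor}
\begin{proof}
  The target is a superstable metric space by Remark~\ref{rmk:Raynaud}.
  A coarse embedding $f$ satisfies $\omega_f(1) < \rho_f(R)$ for large $R$, and so does its restriction to any subspace.
  Apply Theorem~\ref{thm:Main}.
\end{proof}

\begin{cor}
  Tsirelson's space $T$ and its convexifications $T^{(q)}$, for $1 < q < \infty$, do not embed coarsely into any superstable metric space.
\end{cor}
\begin{proof}
  These spaces contain no $\ell_p$, see Figiel \& Johnson \cite{FJ}.
\end{proof}

Braga \& Swift derive their spreading model from a weaker hypothesis than that of Corollary~\ref{cor:Kalton}, and that hypothesis suffices here too.
As usual, a pseudometric is called stable if it is stable on bounded sets.

\begin{cor}
  Let $X$ be an infinite-dimensional Banach space with a translation-invariant stable pseudometric $d$ which is coarsely equivalent to the norm.
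  Then $X$ admits an equivalent stable quasi-norm, and contains an isomorphic copy of $\ell_p$ for some $1 \leq p < \infty$.
\end{cor}
\begin{proof}
  Choose $b > \sup_{\|x\| \leq 1} d(x,0)$.
  The function $g(x) = \min\bigl( d(x,0), b \bigr)$ is locally stable and equals $b$ outside some ball, so it is stable by Lemma~\ref{lem:Local}.
  Apply Proposition~\ref{prp:QuasiNorm} and Theorem~\ref{thm:Lp}.
\end{proof}

The uniform embedding provided by Theorem~\ref{thm:Criterion} takes values in a superstable metric space, even when the original target is a Banach space.
Our method does not decide the following.

\begin{qst}
  If a Banach space embeds coarsely into a superstable Banach space, does it embed uniformly into one?
  Can the quasi-norm in Theorem~\ref{thm:Criterion} always be taken to be a norm?
\end{qst}

\end{document}
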